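\documentclass[12pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Expanding solitons and diameter growth for Type III Ricci flows on closed manifolds}
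\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{\emph{} }
\footnotetext{\emph{2020 Mathematics Subject Classification.} 53E20, 53C23, 53C25.}
\footnotetext{\emph{Key words and phrases.} Ricci flow, expanding soliton, collapse, pushdown, entropy, diameter.}

\begin{abstract}
We consider Ricci flows on closed manifolds that exist for all positive times with curvature $O(t^{-1})$. In every dimension, and with no assumption on diameter, volume or symmetry, we show that the blow-down limits at almost all points and scales are expanding solitons. We also show that the diameter is at most $t^{1/2+o(1)}$. Both results are obtained by pushing the expander entropy down along the collapsed directions.
\end{abstract}

\section{Introduction}

A Ricci flow that exists for all positive times is expected to become self-similar at large scales. The basic class for this problem consists of the \emph{Type III} flows, that is, those with $|\Rm| \leq K/t$ for some $K$. By a theorem of Bamler \cite{Bam}, it contains all immortal flows on closed three-manifolds. The difficulty is that the blow-downs $t^{-1}g(t)$ usually collapse, and then the classical monotone quantities diverge.

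Let $g(t)$, $t \geq 0$, be a Type III flow on a closed, connected manifold $M$ of dimension $n$, and let $t_i \to \infty$ and $x_i \in M$. Choose $y_i \in M$ with $d_{g(t_i)}(x_i,y_i) = O(\sqrt{t_i})$, and pull back $t_i^{-1}g(t_i)$ by the exponential map at $y_i$ to a ball of fixed small radius in $\R^n$. A subsequence converges smoothly to a metric $h$. The metrics obtained in this way are the charts of the blow-down limits along $(x_i,t_i)$, in the sense of Riemannian groupoids \cite{Lo1}. We say that these limits are \emph{expanding solitons} if every such $h$ satisfies
\begin{equation}\label{soliton}
\Ric_h + \tfrac12 \mathcal{L}_X h + \tfrac12 h = 0
\end{equation}
for some vector field $X$ on the ball. As nilmanifolds show, $X$ can only be required to exist locally.

In the absence of collapse, soliton limits are detected by the entropy of Feldman, Ilmanen and Ni \cite{FIN}. Lott \cite{Lo2} adapted it to collapse with abelian symmetry, and proved convergence to homogeneous solitons in dimension three if the diameter is $O(\sqrt t)$. Recently, he removed this assumption for flat, Nil and Sol three-manifolds \cite{Lo3}. In higher dimensions, the collapsing symmetries may be non-abelian, and solitons of the relevant kind need not be locally homogeneous \cite{LT}. B\"ohm and Lafuente \cite{BL1} settled the case of homogeneous flows. In their introduction, they point out that the convergence of a blow-down sequence of a Type III flow to an expanding soliton is unknown in general. Since then, flows invariant under a nilpotent group have been treated by Gindi and Streets \cite{GS} in dimension four, by Gindi \cite{Gin} for bundles with vanishing curvature, and by Wood \cite{Woo} for bundles over the circle.

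In this paper, we assume only the Type III bound. Then the collapse may be of different kinds in different parts of $M$, and the orbit spaces of the limits may be non-compact. To say which base points are typical, we use \emph{conjugate heat flows}. These are the families of probability measures $d\mu_t = u \, dv_{g(t)}$, where $u > 0$ solves $\partial_t u = -\Delta u + Ru$. An example is the conjugate heat kernel based at an arbitrary point.

\begin{theorem}\label{main}
Let $g(t)$ be a Type III Ricci flow on a closed manifold $M$. Then there are closed sets $U_t \subset M$, $t \geq 1$, such that:
\begin{enumerate}
\item If $t_i \to \infty$ and $x_i \in U_{t_i}$, then the blow-down limits along $(x_i,t_i)$ are expanding solitons.
\item Uniformly over all conjugate heat flows $(\mu_t)$ defined for $0 < t < 2T$,
\[
\frac{1}{\log T} \int_1^T \mu_t(U_t) \, \frac{dt}{t} \to 1, \quad \text{as } T \to \infty.
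\]
\end{enumerate}
In particular, $U_t$ is non-empty for a set of times of logarithmic density one, and the flow has a sequence of blow-downs that converges to an expanding soliton.
\end{theorem}

We do not prove that \emph{every} sequence of base points and times leads to a soliton. Our second result, however, holds at all large times. The curvature bound alone gives $\diam(M,g(t)) = O(t^C)$, with $C$ depending on $K$. We show that the exponent is always at most $1/2$.

\begin{theorem}\label{diam}
Let $g(t)$ be a Type III Ricci flow on a closed, connected manifold $M$, and let $\varepsilon > 0$. Then for all large $t$, the manifold $(M,g(t))$ is covered by at most $t^{\varepsilon}$ balls of radius $\sqrt t$. In particular,
\[
\diam(M,g(t)) \leq t^{\frac12 + o(1)}.
\]
\end{theorem}

Thus, the diameter assumption of \cite{Lo2} is automatically satisfied up to a subpolynomial factor, in every dimension. The exponent is attained by closed hyperbolic manifolds.

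The limits in Theorem \ref{main} may be flat, as for a flat torus. There is a non-flat soliton limit as soon as the volume grows like a positive power of $t$ along some sequence.

\begin{corollary}\label{nonflat}
In the setting of Theorem \ref{diam}, let $\kappa := \limsup_{t \to \infty} \log \vol(M,g(t))/\log t$. Then there are $t_i \to \infty$ and $x_i \in M$ such that the blow-down limits along $(x_i,t_i)$ are expanding solitons, and $\lim_i t_i R(x_i,t_i) \leq -\kappa$.
\end{corollary}

One step of the proofs has a parallel in Polymerakis' work \cite{Pol} on the bottom of the spectrum under Riemannian submersions. There, a function on the total space is pushed down to the base by taking its $L^2$-norm along the fibers, after which the fibers act on the base only through their mean curvature. For orbits of a unimodular group, the mean curvature is minus the logarithmic gradient of a volume density. Applied to normal subgroups, this computes the bottom of the spectrum of amenable Lie groups.

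Perelman's functional is the Rayleigh quotient of $\sqrt u$ for $-4\Delta + R$, and we push $\sqrt u$ down along the collapsed directions. No fibration is available, so we define the volume of the ``fiber'' by counting short geodesic loops. The resulting entropy is bounded from above, but we have no monotonicity for it. We show that it is monotone \emph{on average}, by comparing its derivative with the mean curvatures of the orbits of a flag of normal subgroups in a random blow-down limit.

Several ingredients are not ours. The flag and its weights come from Lauret \cite{Lau}. The weighted volume, and the inequality in Proposition \ref{bochner}, are due to B\"ohm and Lafuente \cite{BL1,BL2}. Passing to the base in the expander entropy goes back to Lott \cite{Lo2}. Limits at random base points are modelled on harmonic measures \cite{Gar} and unimodular measures \cite{AB}.

Section \ref{prelim} collects facts about entropy, normal charts and nilpotent Lie algebras. Section \ref{orbits} concerns the volume of orbits of Killing fields. In Section \ref{pushdown}, we push the entropy down and construct the random limits. In Section \ref{limits}, we show that they are solitons, and prove the results stated above.

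\section{Preliminaries}\label{prelim}

Throughout, $g(t)$ is a Type III flow on a closed, connected manifold $M$. Constants $C, c > 0$ may depend on the flow, but not on the point, the time or the conjugate heat flow. We identify symmetric $2$-tensors with endomorphisms, and write $\Delta = \diver \nabla$, $\diver_f Z = \diver Z - \langle \nabla f, Z \rangle$ and $\Delta_f = \diver_f \nabla$.

For a conjugate heat flow on $(0,2T)$, set
\[
f := -\log u, \qquad \F := \int_M (R + |\nabla f|^2) \, d\mu_t, \qquad S := t(\Ric + \nabla^2 f) + \tfrac12 \id.
\]
We will use the identities of Perelman \cite{Per} and Feldman, Ilmanen and Ni \cite{FIN}:
\begin{equation}\label{perelman}
\frac{d}{dt} \int_M \log u \, d\mu_t = \F, \qquad \F' = 2 \int_M |\Ric + \nabla^2 f|^2 d\mu_t \geq \frac{2}{n} \F^2,
\end{equation}
\begin{equation}\label{fin}
t \frac{d}{dt} \Big( t\F + \int_M \log (t^{n/2} u) \, d\mu_t \Big) = 2 \int_M |S|^2 d\mu_t.
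\end{equation}
Since $\F$ is finite on $(0,2T)$, the inequality in (\ref{perelman}) gives
\begin{equation}\label{fisher}
t \F \leq \frac n2 \quad \text{and} \quad t \int_M |\nabla f|^2 d\mu_t \leq C \quad \text{for } t \leq T.
\end{equation}
Finally, integrating by parts, we have for any smooth function $\Phi$ on space-time that
\begin{equation}\label{transport}
t \frac{d}{dt} \int_M \Phi \, d\mu_t = \int_M \T \Phi \, d\mu_t, \quad \text{where } \T\Phi := t \big( \partial_t \Phi - \langle \nabla f, \nabla \Phi \rangle \big).
\end{equation}

\subsection{Normal charts}

Let $B_s \subset \R^n$ be the ball of radius $s$ about $0$, and $I_s := (1-s,1+s)$. A \emph{framed point} is a triple $p = (x,t,e)$, where $t \geq 1$ and $e \colon \R^n \to (T_xM, t^{-1}g(t))$ is a linear isometry. Set
\[
c_p(y) := \exp_x^{g(t)}(ey), \qquad g_p(\tau) := t^{-1} c_p^* g(t\tau).
\]
By Shi's estimates \cite{Shi} (see also \cite{Ham}), we may fix a small $r > 0$ such that the $g_p$ are Ricci flows on $B_{100r} \times I_r$, uniformly bounded in $C^\infty$ and as close to the Euclidean metric in $C^1$ as we need.

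For each $y \in B_{10r}$ with $c_p(y) = x$, there is a unique $\gamma \colon B_{10r} \to B_{20r}$ with $c_p \circ \gamma = c_p$ and $\gamma(0) = y$. These maps form the local fundamental group $\Gamma_p$ (cf.\ \cite{Fuk}). They are isometries of every $g_p(\tau)$, and are determined by their jets $j\gamma := (\gamma(0), d\gamma_0)$. Two points of $B_{4r}$ with the same image under $c_p$ are related by a unique $\gamma \in \Gamma_p$.

The jets lie in a fixed compact set, and if $j\gamma$ is close to $j\gamma'$, then $\gamma^{-1}\gamma'$ is close to the identity. Hence, by the pigeonhole principle,
\begin{equation}\label{packing}
\# \Gamma_p \leq C(\varepsilon) \, \# \{ \gamma \in \Gamma_p : |j\gamma - j\id| < \varepsilon \} \quad \text{for any } \varepsilon > 0.
\end{equation}
Fix a smooth $\chi \colon \R \to [0,1]$ that equals $1$ on $(-\infty,r/2]$ and $0$ on $[r,\infty)$. We define the \emph{collapsed volume} $V$ and its logarithm by
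\[
V(x,t) := \Big( \sum_{\gamma \in \Gamma_p} \chi(|\gamma(0)|) \Big)^{-1}, \qquad \ell := \log V.
\]
They do not depend on $e$. Put $\ell_p(y,\tau) := \ell(c_p(y),t\tau) - \ell(x,t)$.

\begin{lemma}\label{volume}
The function $V$ is smooth and comparable to $1/\#\Gamma_p$. Moreover:
\begin{enumerate}
\item The functions $\ell_p$ are uniformly bounded in $C^\infty(B_{4r} \times I_r)$.
\item For any $s \leq 4r$ and any measurable $w \geq 0$ on $M$,
\[
\int_{B_s} w \circ c_p \, dy \leq \frac{C}{t^{n/2} V(x,t)} \int_{B(x,s\sqrt t)} w \, dv_{g(t)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Short geodesic loops at $c_p(y)$ lift to geodesics from $y$ to the points $\gamma y$, so that
\[
V(c_p(y),t\tau)^{-1} = \sum_{\gamma \in \Gamma_p} \chi \big( \tau^{-1/2} d_{g_p(\tau)}(y,\gamma y) \big).
\]
The terms have uniformly bounded derivatives, and they equal $1$ if $j\gamma$ is close to $j\id$. By (\ref{packing}), the sum is comparable to $\#\Gamma_p$, and its derivatives are $O(\#\Gamma_p)$. This gives (i). For (ii), note that a point of $M$ has at most $\#\Gamma_p$ preimages in $B_{4r}$.
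\end{proof}

The next result is due to Fukaya \cite[Sections 3 and 4]{Fuk}; see also \cite{CFG} and \cite[Section 5]{Lo1}.

\begin{theorem}\label{fukaya}
Suppose that $g_{p_i}(1)$ converges smoothly to $h$, and that $\Gamma_{p_i}$ converges to a set $\Gamma$ of local isometries of $h$. Then a neighborhood of the identity in $\Gamma$ is a local Lie group that acts smoothly, and its Lie algebra is nilpotent.
\end{theorem}

Let $\K$ be the closure of the set of all $g_p(1)$ in $C^\infty_{loc}(B_{4r})$. It is compact, and its elements are interior time slices of smooth Ricci flows, written in normal coordinates. Such metrics are real-analytic \cite{Kot}, and hence so are their Killing fields. Denote by $\K_\Lambda$ the set of $h \in \K$ for which (\ref{soliton}) has a solution on $B_{4r}$ with $|X(0)| + |\nabla X(0)| \leq \Lambda$.

\begin{lemma}\label{continuation}
\begin{enumerate}
\item If $h \in \K$, any solution of (\ref{soliton}) near $0$ extends to a solution on $B_{4r}$.
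\item The set $\K_\Lambda$ is compact.
\item If $p_i = (x_i,t_i,e_i)$, $t_i \to \infty$ and all limit points of $g_{p_i}(1)$ lie in $\K_\Lambda$, then the blow-down limits along $(x_i,t_i)$ are expanding solitons.
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating (\ref{soliton}) gives an equation of the form $\nabla^2 X = \Rm * X + \nabla \Ric$, where the last term stands for a linear combination of permutations of $\nabla\Ric$. Along the rays from $0$, this is a linear ordinary differential equation. Its solution is an analytic vector field on $B_{4r}$ that depends continuously on $h$, $X(0)$ and $\nabla X(0)$. This proves (ii). If the field satisfies (\ref{soliton}) near $0$, it does so everywhere by analyticity, which is (i).

For (iii), join $x_i$ to $y_i$ by a chain of boundedly many points, with consecutive ones at distance at most $r\sqrt{t_i}$. Pass to a subsequence along which the charts at all these points converge. A neighborhood of $0$ in each limit chart is isometric to an open subset of the preceding one. The claim follows from (i) by induction.
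\end{proof}

\subsection{Nilpotent Lie algebras}

Let $\n$ be a nilpotent Lie algebra of dimension $k$. A basis $X_1,\dots,X_k$, with structure constants $\mu_{ab}^c$, and real numbers $w_1,\dots,w_k$ define a filtration $\n^s := \operatorname{span} \{X_a : w_a \geq s\}$. We say that the basis is \emph{adapted} to it. The filtration is \emph{admissible} if $[\n^s,\n^{s'}] \subset \n^{s+s'}$ for all $s,s'$. Equivalently, in any adapted basis,
\begin{equation}\label{admissible}
w_c \geq w_a + w_b \quad \text{whenever } \mu_{ab}^c \neq 0.
\end{equation}

\begin{lemma}\label{weights}
There is a unique admissible filtration that minimizes $\sum_a (w_a - 1)^2$. Its weights are positive, satisfy $\sum_a w_a^2 = \sum_a w_a$, and belong to a finite set that depends only on $k$.
\end{lemma}

\begin{proof}
In a fixed basis, (\ref{admissible}) defines a closed convex cone in $\R^k$, and only finitely many cones occur. Hence a minimizer exists, with weights in a finite set. Any two filtrations have a common adapted basis, so strict convexity gives uniqueness. Varying $w$ by scaling shows that $\sum_a w_a(w_a - 1) = 0$.

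If $\n$ is abelian, then all $w_a = 1$. Otherwise, let $\beta$ be the vector of minimal norm in the convex hull of the vectors $\epsilon_c - \epsilon_a - \epsilon_b$ with $\mu_{ab}^c \neq 0$, where $(\epsilon_a)$ is the standard basis of $\R^k$. The point of the cone nearest to $\mathbf 1 = (1,\dots,1)$ is $\mathbf 1 + \beta/|\beta|^2$. Our minimizer thus corresponds to a basis in which $|\beta|$ is maximal. That is, $\beta$ labels the stratum of $\n$ in the sense of Lauret. He proved that $\beta + |\beta|^2 \mathbf 1$ has positive entries whenever the stratum contains a nilpotent Lie algebra \cite[Section 2]{Lau}.
\end{proof}

From now on, we use only this filtration. Let $0 = s_0 < s_1 < \dots < s_m$, where $s_1,\dots,s_m$ are the distinct weights, and put $\n_j := \n^{s_j}$ and $\delta_j := s_j - s_{j-1} > 0$. Since the weights are positive, $\n = \n_1 \supset \dots \supset \n_m$ is a flag of ideals.

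Fix an adapted basis. For an inner product $G$ on $\n$, let $v_j(G)$ be the $G$-volume of the parallelepiped spanned by the basis vectors in $\n_j$, and set
\[
\phi(G) := \sum_{j=1}^m \delta_j \log v_j(G).
\]
Changing the adapted basis changes $\phi$ by an additive constant. If $k = 0$, we set $\phi = 0$ and $v_1 = 1$.

\begin{lemma}\label{character}
The function $\phi - \log v_1$ is the same for any two adapted bases with the same structure constants.
\end{lemma}

\begin{proof}
The two bases differ by an automorphism $\alpha$, which preserves the filtration by uniqueness. Let $\mathfrak e_\lambda \subset \n$ be the sum of the generalized eigenspaces of $\alpha$ for the eigenvalues of modulus $e^\lambda$. This is a grading of $\n$, and each $\n_j$ is a graded subspace. Choose an adapted basis with $X_a \in \mathfrak e_{\lambda_a}$. Then the weights $w_a + \varepsilon \lambda_a$ satisfy (\ref{admissible}) for all $\varepsilon \in \R$, and minimality yields
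\[
0 = \sum_a (w_a - 1)\lambda_a = \sum_j \delta_j \log |\det \alpha|_{\n_j}| - \log |\det \alpha|.
\]
The right hand side is the difference of the two functions.
\end{proof}

\section{Orbits of nilpotent Lie algebras of Killing fields}\label{orbits}

In this section, $\n$ is a $k$-dimensional nilpotent Lie algebra of Killing fields on a connected, real-analytic Riemannian manifold $(B,g)$. Each $x \in B$ determines two quadratic forms on $\n$,
\[
G_x(X,X) := |X|^2(x), \qquad G^+_x(X,X) := |X|^2(x) + |\nabla X|^2(x).
\]
The second one is positive definite. We call $x$ \emph{regular} if the first one is.

\begin{lemma}\label{regular}
Almost every point of $B$ is regular.
\end{lemma}

\begin{proof}
Since $\det G_x$ is analytic, it suffices to find one regular point. Choose $x$ such that $\n(x) \subset T_xB$ has maximal dimension, and let $X \in \n$ vanish at $x$. Then $\ad X$ is skew-symmetric for $G_x^+$ and nilpotent, hence zero. It follows that $\nabla X$ vanishes on $\n(x)$.

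As $\dim \n(y)$ is constant near $x$, there is a smooth map $y \mapsto X_y \in \n$ with $X_x = X$ and $X_y(y) = 0$. Differentiating this relation shows that $\nabla X$ maps $T_xB$ into $\n(x)$. Being skew-symmetric, $\nabla X$ vanishes at $x$, and so $X = 0$.
\end{proof}

On the regular set, we regard $v_j = v_j(G_x)$ and $\phi = \phi(G_x)$ as functions of $x$. Let $P_j$ be the orthogonal projection onto $\n_j(x)$, and
\[
D := \sum_j \delta_j P_j.
\]
The non-zero eigenvalues of $D$ are the weights, so Lemma \ref{weights} gives
\begin{equation}\label{trace}
|D|^2 = \tr D.
\end{equation}
The orbits of $\n_j$ have mean curvature $-\nabla \log v_j$. The next lemma expresses this in the form that we need (compare with \cite[Lemma 2.5 and Corollary 4.3]{Pol}).

\begin{lemma}\label{mean}
On the regular set, the functions $v_j$ are $\n$-invariant and $\diver D = -\nabla \phi$. For any $\n$-invariant function $f$, we have that $\langle \nabla^2 f, D \rangle = \langle \nabla f, \nabla \phi \rangle$.
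\end{lemma}

\begin{proof}
For $X \in \n$, nilpotency gives $X \log v_j = \tr (\ad X|_{\n_j}) = 0$. Let $(X_a)$ be a basis of $\n_j$ that is orthonormal at $x$, and put $G_{ab} := \langle X_a, X_b \rangle$. At $x$, we have
\[
\sum_a \nabla_{X_a} X_a = -\tfrac12 \sum_a \nabla G_{aa} = -\nabla \log v_j.
\]
Since $\nabla^2 f(X_a,X_a) = -\langle \nabla_{X_a}X_a, \nabla f \rangle$, the last assertion follows. Writing $P_j = \sum G^{ab} X_a \otimes X_b$, we find at $x$ that
\[
\diver P_j = \sum_a \nabla_{X_a}X_a + \sum_b \tr (\ad X_b|_{\n_j}) X_b = -\nabla \log v_j. \qedhere
\]
\end{proof}

The inequality in the next proposition is a form of the estimates in \cite{BL2}. We include a proof, since we need the case of equality.

\begin{proposition}\label{bochner}
On the regular set,
\[
Q := \Delta \phi + \langle \Ric, D \rangle \geq 0.
\]
If $Q$ vanishes near a regular point $x$, then there is a vector field $Y$ near $x$ with $\mathcal L_Y g = 2D$, $Y(x) = 0$ and $\nabla Y(x) = D$.
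\end{proposition}

\begin{proof}
Choose an adapted basis $(X_a)$ that is orthonormal at $x$, and an orthonormal basis $(e_\alpha)$ of $\n(x)^\perp$. Let $J_j$ be the set of $a$ with $X_a \in \n_j$. Bochner's formula $\frac12 \Delta |X|^2 = |\nabla X|^2 - \Ric(X,X)$ for Killing fields gives, at $x$,
\begin{equation}\label{logdet}
\Delta \log v_j + \langle \Ric, P_j \rangle = \sum_{a \in J_j} |\nabla X_a|^2 - \frac12 \sum_{a,b \in J_j} |\nabla G_{ab}|^2.
\end{equation}
Put $A_a^{\alpha\beta} := \langle \nabla_{e_\alpha} X_a, e_\beta \rangle$ and $L^\alpha_{ab} := \langle \nabla_{e_\alpha} X_a, X_b \rangle$. Since $[X_a,X_b] \perp e_\alpha$, the matrix $L^\alpha$ is symmetric, and $e_\alpha G_{ab} = 2L^\alpha_{ab}$. Hence the terms on the right of (\ref{logdet}) that involve a normal direction add up to
\[
\sum_{a \in J_j} \sum_{\alpha,\beta} (A_a^{\alpha\beta})^2 + 2 \sum_{a \in J_j,\, b \notin J_j} \sum_\alpha (L_{ab}^\alpha)^2.
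\]
The remaining terms form the right hand side of (\ref{logdet}) for the local orbit $O$ of $\n$ through $x$. As $v_j$ is constant on $O$, their sum is $\langle \Ric_O, P_j \rangle$. The orbit is locally a nilpotent Lie group with a left-invariant metric, so that
\[
\Ric_O(X_c,X_c) = \frac14 \sum_{a,b} (\mu_{ab}^c)^2 - \frac12 \sum_{a,b} (\mu_{ca}^b)^2.
\]
Multiplying by $\delta_j$ and summing over $j$, we obtain
\[
Q = \sum w_a (A_a^{\alpha\beta})^2 + \sum |w_a - w_b| (L_{ab}^\alpha)^2 + \frac14 \sum (w_c - w_a - w_b)(\mu_{ab}^c)^2.
\]
All terms are non-negative, by (\ref{admissible}) and Lemma \ref{weights}.

Suppose that $Q = 0$ near $x$. Since the weights are positive, the first sum shows that the distribution normal to the orbits is integrable. Let $\Sigma$ be its local leaf through $x$. For $y \in \Sigma$, regard $D$ as an endomorphism $D_y$ of $\n \cong \n(y)$. By the second sum, the $G_y$-orthogonal splitting of the flag is constant along $\Sigma$, and so $D_y = D_x$. By the third sum, $D_x$ is a derivation.

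Let $N$ be the local group generated by $\n$. The map $(a,y) \mapsto ay$ identifies a neighborhood of $x$ with an open set in $N \times \Sigma$. There, $g$ is the sum of the metric of $\Sigma$ and the left-invariant metrics on $N$ defined by the $G_y$. Let $Y$ generate the flow $(a,y) \mapsto (\sigma_s(a),y)$, where $\sigma_s$ is the automorphism with differential $e^{sD_x}$. This flow replaces $G_y$ by $G_y(e^{sD_x} \cdot, e^{sD_x} \cdot)$. Hence $\mathcal L_Y g$ is $N$-invariant and equals $2D$ along $\Sigma$. As $D$ is $N$-invariant, $\mathcal L_Y g = 2D$. The values of $Y$ and $\nabla Y$ at $x$ follow from the definition.
\end{proof}

\section{Pushing down the entropy}\label{pushdown}

If $M$ collapses along a fibration, then up to bounded factors, $t^{n/2} V u$ is the integral of $u$ over the fiber, measured against the volume element of the rescaled base. It therefore plays the role of the square of the pushdown of $\sqrt u$ in \cite{Pol}. Accordingly, for a conjugate heat flow on $(0,2T)$, we define the \emph{pushed-down entropy}
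\[
\mathcal A(t) := t\F + \int_M \log (t^{n/2} V u) \, d\mu_t.
\]
By (\ref{fin}) and (\ref{transport}),
\begin{equation}\label{derivative}
t \mathcal A'(t) = \int_M \big( 2|S|^2 + \T\ell \big) \, d\mu_t.
\end{equation}

\begin{lemma}\label{bounded}
For $T \geq 1$, we have that $\mathcal A(1) \geq -C$ and $\mathcal A(T) \leq C$.
\end{lemma}

\begin{proof}
The first bound follows from $\F \geq \min R$ and Jensen's inequality. For $t = T$, the parabolic mean value inequality in the chart $c_p$ and Lemma \ref{volume}(ii) give
\[
u(x,t) \leq C \int_{I_r} \int_{B_{4r}} u(c_p(y),t\tau) \, dy \, d\tau \leq \frac{C}{t^{n/2}V(x,t)}.
\]
Together with (\ref{fisher}), this yields the second bound.
\end{proof}

\subsection{Limit measures}

Given a conjugate heat flow on $(0,2T)$, the \emph{state} of a framed point $p = (x,t,e)$ with $t \leq T$ is the quadruple $(g_p,u_p,\ell_p,\nu_p)$, where
\[
u_p(y,\tau) := \frac{u(c_p(y),t\tau)}{u(x,t)}, \qquad \nu_p := V(x,t) \sum_{\gamma \in \Gamma_p,\ |\gamma(0)| < r} \delta_{j\gamma}.
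\]
The first three entries are taken on $B_{4r} \times I_r$, with the $C^\infty_{loc}$-topology. The last one is a measure on $B_r \times GL(n,\R)$, with the vague topology. Let $\X$ be the closure of the set of all states, for all conjugate heat flows. It is a Polish space, and we call its elements $\omega = (g,u,\ell,\nu)$ states as well. The entries $g$, $\ell$ and $\nu$ range over compact sets, by Lemma \ref{volume}.

In any state, $u$ is a non-negative solution of the conjugate heat equation with $u(0,1) = 1$. By the strong maximum principle, it is positive at $\tau = 1$. So $f = -\log u$ and $S$ are defined on $B_{4r} \times \{1\}$. We regard $|\nabla f|$, $|S|$, $\T\ell$ and similar quantities as functions on $\X$, by evaluating them at the \emph{base point} $(0,1)$. The three just named are continuous.

Let $T_i \to \infty$, and for each $i$, take a conjugate heat flow on $(0,2T_i)$, with entropy $\mathcal A_i$. Choose $t \in [1,T_i]$ with law $dt/(t \log T_i)$, then $x$ with law $\mu_t$, and then a frame $e$ uniformly. Let $\PP_i$ be the law of the resulting state, and $\E_i$ the corresponding expectation. Put $\mathfrak m(\omega) := \int_{B_{4r} \times I_r} u \, dy \, d\tau$.

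\begin{lemma}\label{tight}
After passing to a subsequence, $\PP_i$ converges weakly to a probability measure $\PP$ on $\X$. Its expectation satisfies $\E[\mathfrak m + |\nabla f|^2 + |S|^2] < \infty$ and
\begin{equation}\label{upper}
\E \big[ 2|S|^2 + \T\ell \big] \leq \liminf_i \frac{\mathcal A_i(T_i)}{\log T_i} \leq 0.
\end{equation}
\end{lemma}

\begin{proof}
For $y \in \R^n$, let $p \cdot y$ be the framed point obtained by parallel transport of $e$ along the geodesic $s \mapsto c_p(sy)$, $0 \leq s \leq 1$. The map $p \mapsto p \cdot y$ preserves the Liouville measure on the frame bundle of $g(t)$. Hence $\E_i[u(y,\tau)]$ is an average of the integrals $\int_M u(\cdot,t\tau) \, dv_{g(t)}$, which are bounded. Thus $\E_i[\mathfrak m] \leq C$. By interior parabolic estimates, the sets $\{\mathfrak m \leq \Lambda\}$ are compact, and so the sequence is tight.

By (\ref{fisher}) and Lemma \ref{volume}(i), the functions $|\nabla f|$ and $\T\ell$ are bounded in $L^2(\PP_i)$. In particular, $\E_i[\T\ell] \to \E[\T\ell]$. Formula (\ref{derivative}) says that
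\[
\E_i \big[ 2|S|^2 + \T\ell \big] = \frac{\mathcal A_i(T_i) - \mathcal A_i(1)}{\log T_i}.
\]
The assertions follow from Lemma \ref{bounded}, since integrals of non-negative, lower semicontinuous functions are lower semicontinuous under weak convergence.
\end{proof}

We call any such $\PP$ a \emph{limit measure}.

\subsection{Integration by parts}

Define the space $\X'$ of \emph{small states} like $\X$, with $r' := r/100$ in place of $r$ in the domains, and with the same function $V$. A state $\omega \in \X$ can be \emph{recentered} at a point $(y,\tau) \in B_{r'} \times I_{r'}$, given an orthonormal frame of $\tau^{-1}g(\tau)$ at $y$. To do so, we rescale parabolically by $\tau^{-1}$ and pass to the normal chart at $y$. We subtract $\ell(y,\tau)$ from $\ell$, and divide $u$ by $u(y,\tau)$. If $\tau \neq 1$, we discard $u$ instead. Finally, we replace $\nu$ by $e^{\ell(y,\tau)}$ times its image under the conjugation of local isometries by the new chart.

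Recentering is continuous, and on the states of framed points it is the change of framed point. Let $\omega \cdot y \in \X'$ be the recentering at $(y,1)$, with the frame parallel along the ray from $0$. Functions on $\X'$ are regarded as functions on $\X$ through $\omega \mapsto \omega \cdot 0$.

A \emph{local function} is an $O(n)$-invariant Borel function on $\X'$ that depends only on the germs of $g$, $u$, $\ell$ at the base point and the germ of $\nu$ at $j\id$. \emph{Local vector fields} and tensors are defined in the same way, with equivariance in place of invariance. By recentering, a local function defines a function on $B_{r'}$ for each $\omega \in \X$, and on $B_{r'} \times I_{r'}$ if it does not involve $u$. Smoothness and derivatives always refer to these functions on the charts. No continuity in $\omega$ is required.

\begin{proposition}\label{parts}
Let $\PP$ be a limit measure.
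\begin{enumerate}
\item For any Borel function $\Phi \geq 0$ on $\X'$ and $y \in B_{r'}$, we have $\E[\Phi(\omega \cdot y) \, u(y,1)] = \E[\Phi]$.
\item If $Z$ is a smooth local vector field with $\E[|Z|^2 + |\nabla Z|] < \infty$, then $\E[\diver_f Z] = 0$.
\item If $\Phi$ is a smooth local function that does not involve $u$, and $\Phi$, $\nabla \Phi$, $\partial_\tau \Phi$ are uniformly bounded, then $\E[\T\Phi] = 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The identity in (i) holds for $\PP_i$, by invariance of the Liouville measure. Since $(p \cdot y) \cdot (-y) = p$, the same invariance gives
\[
\E_i \big[ u(y,1) \mathbf 1_{\{u(y,1) > \Lambda\}} \big] = \PP_i \big( u(-y,1) < 1/\Lambda \big).
\]
As $\Lambda \to \infty$, the right hand side tends to zero uniformly in $i$, because the sequence is tight and $u(-y,1)$ is a positive, continuous function on $\X$. So $u(y,1)$ is uniformly integrable, and the identity passes to the limit for bounded, continuous $\Phi$. Both sides are integrals of $\Phi$ against finite Borel measures, which therefore coincide. This proves (i).

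For (ii), let $(\epsilon_a)$ be the standard basis of $\R^n$, and $Z_a$ the components of $Z$. The function $\Phi_a := \nabla_a Z_a - Z_a \nabla_a f$ is integrable, and
\[
\frac{d}{ds} \big( Z_a(\omega \cdot s\epsilon_a) \, u(s\epsilon_a,1) \big) = \Phi_a(\omega \cdot s\epsilon_a) \, u(s\epsilon_a,1).
\]
Integrate over $[0,r'/2]$ and take expectations. By (i) and Fubini's theorem, $\E[\Phi_a] = 0$. Summing over $a$ gives (ii).

For (iii), fix $\tau \in (1,1+r')$ and put $J_\tau := u(0,\tau) \sqrt{\det g(\tau)(0)}$. On the state of $(x,t,e)$, this is the density of $\mu_{t\tau}$ with respect to $\mu_t$ at $x$. Let $\Theta$ be a bounded, continuous, $O(n)$-invariant function on $\X'$ that does not involve $u$, and write $\Theta(0,\tau)$ for its value after recentering at $(0,\tau)$. Then $\E_i[\Theta(0,\tau) J_\tau]$ and $\E_i[\Theta]$ are logarithmic averages of the same bounded function over $[\tau,\tau T_i]$ and $[1,T_i]$. Their difference tends to zero. By the Harnack inequality, $J_\tau$ is bounded on $\X$. Hence
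\[
\E[\Theta(0,\tau) J_\tau] = \E[\Theta].
\]
As before, this extends to Borel functions, and in particular to $\Phi$.

Now $\partial_\tau J_\tau = -\Delta u \sqrt{\det g}$, which is bounded by $C \mathfrak m$ by interior estimates. So we may differentiate at $\tau = 1$, and obtain $\E[\partial_\tau \Phi + \Phi \Delta_f f] = 0$. Applying (ii) to $Z = \Phi \nabla f$ gives $\E[\Phi \Delta_f f] = -\E[\langle \nabla f, \nabla \Phi \rangle]$, which completes the proof.
\end{proof}

\section{Blow-down limits}\label{limits}

We first attach a Lie algebra of Killing fields to each state. We then use it to compute $\E[\T\ell]$, and show that the left hand side of (\ref{upper}) cannot be negative.

\subsection{The symmetries of a state}

Let $\omega = (g,u,\ell,\nu)$ be the limit of the states of framed points $p_i$. By (\ref{packing}), the $\varepsilon$-neighborhood of any $j\gamma$ with $\gamma \in \Gamma_{p_i}$ and $|\gamma(0)| < r - \varepsilon$ has $\nu_{p_i}$-measure at least $c(\varepsilon)$. Hence the jets of the elements of $\Gamma_{p_i}$ converge, in $B_r \times GL(n,\R)$, to the support of $\nu$.

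By Theorem \ref{fukaya}, this support is a local Lie group near the identity. Its Lie algebra $\n = \n_\omega$ is a nilpotent Lie algebra of vector fields on $B_{2r}$, which preserve $u$, $\ell$ and every $g(\tau)$. Counting measures are left-invariant, so $\nu$ is a local Haar measure. It therefore determines a Lebesgue measure $\nu_\n$ on $\n$ (a positive number, if $\n = 0$). The same applies to small states. Recentering at $(y,\tau)$ preserves $\n$ and multiplies $\nu_\n$ by $e^{\ell(y,\tau)}$.

The space of $1$-jets at $0$ of the fields in $\n$ is the tangent space to the support of $\nu$ at $j\id$. This space and $\nu_\n$ are recovered as limits from the mass and the second moments of $\nu$ on small balls, so they are Borel in $\omega$. The bracket is determined by the $1$-jets and the curvature, and the filtration of Lemma \ref{weights} depends semialgebraically on the bracket. Consequently, all objects below are Borel.

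We apply Section \ref{orbits} to $\n$ and the metrics $\tau^{-1}g(\tau)$. This gives $G$, $G^+$, $D$, $Q$ and $\phi$. We also set
\[
\phi^+ := \phi(G^+), \qquad \rho := \phi - \phi^+ \in [-\infty,0].
\]
The functions $\phi$ and $\phi^+$ depend on the adapted basis through the same additive constant. So $\rho$, $\nabla\phi$, $D$ and $Q$ are local. In each chart, $\rho$ is continuous, and it equals $-\infty$ exactly at the points that are not regular.

\begin{lemma}\label{derivatives}
The derivatives $\nabla \phi^+$, $\nabla^2 \phi^+$ and $\partial_\tau \phi^+$ are uniformly bounded. On $\{\rho \geq -L\}$, the same derivatives of $\phi$ are bounded by a constant $C(L)$.
\end{lemma}

\begin{proof}
Fields in $\n$ satisfy $\nabla^2 X = \Rm * X$ and $\partial_\tau \nabla X = \nabla \Ric * X$. Hence these derivatives of $G(X,X)$ and $G^+(X,X)$ are bounded by $C G^+(X,X)$, which gives the first claim. Since $G \leq G^+$, every term of $\rho = \sum_j \delta_j \log (v_j(G)/v_j(G^+))$ is non-positive. If $\rho \geq -L$, the term with $j = 1$ shows that $G \geq e^{-2L/\delta_1} G^+$. As $\delta_1$ takes finitely many values, the second claim follows.
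\end{proof}

Neither $\ell$ nor $\phi^+$ is a local function, since each is defined only up to a constant. The point of the next lemma is that their difference can be made into one.

\begin{lemma}\label{coboundary}
There is a real-valued local function $\Psi$ that does not involve $u$, such that $\Psi - (\ell - \phi^+)$ is constant on $B_{r'} \times I_{r'}$ for every $\omega \in \X$.
\end{lemma}

\begin{proof}
Let $e^\theta$ be the ratio of $\nu_\n$ to the Lebesgue measure defined by $G^+$ at the base point. Then $\theta$ is a local function. By the behavior of $\nu_\n$ under recentering, $\theta = \ell - \log v_1(G^+) + \text{const}$ in each chart.

For each isomorphism class of nilpotent Lie algebras of dimension $k$, choose the structure constants of one adapted basis. By definable choice \cite[Chapter 6, Section 1]{vdD}, these constants, and a basis that realizes them, can be chosen to depend semialgebraically on the bracket. Let $\psi$ be the value of $\phi(G^+) - \log v_1(G^+)$ at the base point, computed in such a basis. By Lemma \ref{character}, it does not depend on which such basis is used. So $\psi$ is a local function, and one basis computes it on the whole chart. Then $\Psi := \theta - \psi$ has the required property.
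\end{proof}

\subsection{Monotonicity on average}

Let $\PP$ be a limit measure. At a regular base point, put
\[
q := \langle \Ric + \nabla^2 f, D \rangle = \langle S, D \rangle - \tfrac12 \tr D.
\]
Since $f$ is $\n$-invariant, Lemma \ref{mean} and the Ricci flow equation for $\tau^{-1}g(\tau)$ give
\begin{equation}\label{phi}
\T\phi = -\langle S, D \rangle, \qquad \Delta_f \phi = Q - q.
\end{equation}

\begin{lemma}\label{average}
The base point is regular almost surely, and
\[
\E[\T\ell] = -\E[\langle S, D \rangle], \qquad \E[Q] \leq \E[q].
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{parts}(i) to the indicator function of $\{\rho = -\infty\}$, and integrate over $y \in B_{r'}$. By Lemma \ref{regular}, this set has probability zero.

Let $\zeta_L$ be a smooth function on $\R$ whose derivative is compactly supported, takes values in $[0,1]$, and equals $1$ on $[-L,L]$. By Lemmas \ref{volume}, \ref{derivatives} and \ref{coboundary}, Proposition \ref{parts}(iii) applies to $\zeta_L(\Psi)$ and $\zeta_L(\rho)$. Thus
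\[
\E[\zeta_L'(\Psi) \T\Psi] = \E[\zeta_L'(\rho) \T\rho] = 0.
\]
The functions $\T\ell$ and $\T\phi^+$ are bounded by $C(1 + |\nabla f|)$, and $\T\phi$ is bounded by $C|S|$. So all three are integrable. Letting $L \to \infty$, we obtain $\E[\T\ell] = \E[\T\phi^+] = \E[\T\phi]$. The first identity follows from (\ref{phi}).

Next, let $\eta_L \colon \R \to [0,1]$ be smooth, equal to $0$ on $(-\infty,-2L]$ and to $1$ on $[-L,\infty)$, with $0 \leq \eta_L' \leq 2/L$. The local vector field $Z := \eta_L(\rho) \nabla \phi$ is smooth, and $Z$ and $\nabla Z$ are bounded by Lemma \ref{derivatives}. We have
\[
\diver_f Z = \eta_L(\rho)(Q - q) + \eta_L'(\rho) \langle \nabla \phi - \nabla \phi^+, \nabla \phi \rangle \geq \eta_L(\rho)(Q - q) - \frac{|\nabla \phi^+|^2}{2L}.
\]
Proposition \ref{parts}(ii) yields $\E[\eta_L(\rho) Q] \leq \E[\eta_L(\rho) q] + C/L$. Since $Q \geq 0$ and $q$ is integrable, we may let $L \to \infty$.
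\end{proof}

\begin{proposition}\label{key}
There is $\Lambda > 0$ such that for any limit measure,
\[
\E \big[ 2|S|^2 + \T\ell \big] = 0, \quad \text{and} \quad g(1) \in \K_\Lambda \ \text{almost surely}.
\]
\end{proposition}

\begin{proof}
By (\ref{trace}), we have $2|S|^2 - \langle S, D \rangle = 2|S - \frac12 D|^2 + q$. Hence Lemma \ref{average} and (\ref{upper}) give
\[
0 \geq \E \big[ 2|S|^2 + \T\ell \big] = \E \big[ 2|S - \tfrac12 D|^2 + q \big] \geq \E \big[ 2|S - \tfrac12 D|^2 + Q \big].
\]
Since $Q \geq 0$, equality holds throughout. This proves the first assertion, and shows that almost surely
\begin{equation}\label{rigid}
\Ric + \nabla^2 f + \tfrac12 \id = \tfrac12 D, \qquad Q = 0
\end{equation}
at the base point. By Proposition \ref{parts}(i), the positivity of $u(y,1)$ and Fubini's theorem, for almost every $\omega$, these equations hold at almost every $y \in B_{r'}$. By continuity, they hold near $0$.

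Let $Y$ be the field from Proposition \ref{bochner}. Then $X := \nabla f - \frac12 Y$ solves (\ref{soliton}) near $0$, and it extends to $B_{4r}$ by Lemma \ref{continuation}(i). By (\ref{rigid}), $\nabla^2 f$ is uniformly bounded, and hence so is $\nabla X(0)$. It remains to bound $X(0) = \nabla f(0)$.

The trace of (\ref{rigid}) shows that $R + \Delta f$ is constant near $0$. Its divergence, together with Lemma \ref{mean}, then gives $\nabla \phi = \nabla R - 2\Ric(\nabla f)$. Consider the smooth local function $H := \Delta_f f = \Delta f - |\nabla f|^2$. Using (\ref{rigid}) and $D \nabla f = 0$, we compute
\[
\nabla H = -\nabla R - 2\nabla^2 f(\nabla f) = -\nabla R + 2\Ric(\nabla f) + \nabla f = \nabla f - \nabla \phi.
\]
In particular, $|\nabla H| + |\nabla^2 H| \leq C(1 + |\nabla f|)$ almost surely. Moreover, $q = 0$ by (\ref{trace}) and (\ref{rigid}). So $\Delta_f \phi = 0$ by (\ref{phi}), and therefore $\Delta_f H = H$. Applying Proposition \ref{parts}(ii) to $\arctan (H) \nabla H$, we get
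\[
\E \Big[ H \arctan H + \frac{|\nabla H|^2}{1 + H^2} \Big] = 0.
\]
Thus $H = 0$ almost surely, which means that $|\nabla f|^2 = \Delta f \leq C$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{main}:} Fix a bounded metric that induces the topology of $\K$. The function $\omega \mapsto \dist(g(1),\K_\Lambda)$ is bounded and continuous on $\X$. By Proposition \ref{key}, it has expectation zero for every limit measure. Put $d(x,t) := \min_e \dist(g_{(x,t,e)}(1),\K_\Lambda)$. Any sequence of conjugate heat flows with $T_i \to \infty$ has a subsequence that defines a limit measure, by Lemma \ref{tight}. Hence there is a positive, non-increasing function $\varepsilon(T) \to 0$ such that
\[
\frac{1}{\log T} \int_1^T \int_M d(x,t) \, d\mu_t \, \frac{dt}{t} \leq \varepsilon(T)^2
\]
for all $T > 1$ and all conjugate heat flows on $(0,2T)$.

Let $U_t := \{ x : d(x,t) \leq \varepsilon(t) \}$. Then (i) follows from Lemma \ref{continuation}(ii) and (iii). For $t \leq T$, we have $d > \varepsilon(T)$ outside $U_t$. By Markov's inequality, the average in (ii) is at least $1 - \varepsilon(T)$. \qed \medskip

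\noindent\emph{Proof of Theorem \ref{diam}:} Let $N(t)$ be the largest number of disjoint balls of radius $r\sqrt t$ in $(M,g(t))$. Then $M$ is covered by $N(t)$ balls of radius $2r\sqrt t \leq \sqrt t$, and its diameter is at most $2N(t)\sqrt t$. So it suffices to show that $\log N(t) = o(\log t)$.

By Lemma \ref{volume}, the integral of $(t^{n/2}V)^{-1}$ over any ball of radius $r\sqrt t$ is at least $c$. Thus
\[
\mathcal N(t) := \int_M \frac{dv_{g(t)}}{t^{n/2}V} \geq c \, N(t).
\]
Given $T > 1$, consider the conjugate heat flow with $u = (\mathcal N t^{n/2} V)^{-1}$ at $t = 2T$. At that time $\nabla f = \nabla \ell$, so that $\F(2T) \leq C/T$ and $\mathcal A(2T) \leq C - \log N(2T)$. Since $\F$ is non-decreasing, $t \int |\nabla f|^2 d\mu_t \leq C$ on $[T,2T]$. By (\ref{derivative}), we have $t\mathcal A' \geq -C$ there, and hence
\[
\mathcal A(T) \leq C - \log N(2T).
\]
Suppose that $N(2T_i) \geq T_i^\varepsilon$ for some $\varepsilon > 0$ and $T_i \to \infty$. By (\ref{upper}), these conjugate heat flows give a limit measure with $\E[2|S|^2 + \T\ell] \leq -\varepsilon$. This contradicts Proposition \ref{key}. \qed \medskip

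\noindent\emph{Proof of Corollary \ref{nonflat}:} Choose $T_i \to \infty$ with $\log \vol(M,g(2T_i))/\log T_i \to \kappa$, and take the conjugate heat flows for which $u$ is constant at time $2T_i$. By Jensen's inequality, $\int \log u \, d\mu_1 \geq -C$. Using (\ref{perelman}) and $\F \geq \int R \, d\mu_t \geq -C/t$, we obtain
\[
\int_1^{T_i} \int_M R \, d\mu_t \, dt \leq \int_1^{2T_i} \F \, dt + C \leq -\log \vol(M,g(2T_i)) + C.
\]
Hence a limit measure of this sequence satisfies $\E[R] \leq -\kappa$. By Proposition \ref{key}, its support contains a state with $g(1) \in \K_\Lambda$ and $R(0,1) \leq -\kappa$. Under $\PP_i$, the probability that $t$ lies in a given bounded interval tends to zero. So this state is a limit of states of framed points $(x_i,t_i,e_i)$ with $t_i \to \infty$, and Lemma \ref{continuation}(iii) completes the proof. \qed

\end{document}
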